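# Exponential Loss of Information in Non-Abelian Group Synchronization on the Planar Grid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Group synchronization asks for the relative values of unknown group elements on the vertices of a graph, given noisy measurements along its edges. On grids of dimension at least three, distant elements can be compared when the noise is weak. In the plane, arguments of Mermin–Wagner type show only that information decays like a power of the distance, whereas Polyakov's prediction for non-abelian spin systems suggests exponential decay at every noise level. We prove this Bayesian form of the prediction. For every compact connected semisimple Lie group and every measurement model with Fisher information at most $\beta$ per edge, posterior correlations on $\mathbb Z^2$ decay exponentially, with correlation length at most $\exp\{(4\pi+o(1))\beta\}$. A multiscale estimator shows that the exponential dependence on $\beta$ is correct, and semisimplicity cannot be dropped. The proof uses efficiency theory on parameter manifolds: curvature removes a fixed amount of information at each length scale. We apply the results to the estimation of rotations and to spin systems on the Nishimori line.

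**Index Terms:** Group Synchronization, Efficient Information, Lie Groups, Nishimori Line, Decay of Correlations

## I. Introduction

Recovering orientations from noisy relative measurements is a basic task in imaging, robotics and sensor networks [2], [3]. In its abstract form, each vertex $x$ of a graph carries an unknown element $\theta_x$ of a compact group $G$. Each edge $e=(x,y)$ carries a measurement $Y_e$ whose law depends on $\theta_x^{-1}\theta_y$. On a grid, the main issue is how much the data reveal about $\theta_0^{-1}\theta_x$ when $x$ is far from the origin. Three facts are known.

1. In dimension at least three, a non-vanishing amount of information survives if the noise is weak [4], [5].
2. In the plane the same holds for $\mathbb Z_2$, but not for $SO(2)$ with smooth noise [4].
3. In every dimension, information decays exponentially if the noise is strong [6], [7].

These facts leave a gap that includes rotations of three-dimensional space measured over a planar network:

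> *For a group such as $SO(3)$, does information on $\mathbb Z^2$ decay exponentially however weak the noise is? If so, on what length scale?*

We answer the first question affirmatively and determine the logarithm of the length scale up to a constant factor.

### A. Statistical Motivations

*1) Polyakov's prediction.* Polyakov [8] predicted that planar spin systems with non-abelian continuous symmetry have exponentially decaying correlations at all positive temperatures. The predicted correlation length is exponential in the inverse temperature. The posterior of a synchronization problem is a spin system with such a symmetry and with quenched disorder on the Nishimori line [5], [9]. Our question is the prediction for this class of systems.

*2) Curvature in efficiency bounds.* Sun, Lin and Liu [1] develop efficiency theory for manifold-valued parameters. They perturb by the exponential map, transport tangent vectors to a common space, and obtain efficient scores by removing nuisance directions. For a fixed manifold, curvature disappears from the first-order bound. On a grid, nuisance parameters are present at every scale, and the small effects of curvature can add up.

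### B. Related Literature

The closest works are those of Abbe, Massoulié, Montanari, Sly and Srivastava [4] and of Garban and Spencer [5]. Planar impossibility results rest on the Mermin–Wagner mechanism [10], whose quantitative forms give power-law upper bounds [11], [12]. This mechanism uses a single one-parameter subgroup, so it cannot distinguish $SO(3)$ from $SO(2)$. To our knowledge, no decay faster than a power was known for synchronization at weak noise.

Intrinsic Cramér–Rao bounds for synchronization appear in [3], and exact minimax risks on dense random graphs in [13]. Recent work addresses algorithms [14] and computational barriers [15].

Several ingredients of our proofs have precedents. Lemma III.1 is a Ward identity in the sense of [16], and logarithmic cutoffs are classical [11]. Exchanging a linear statistic for a quadratic one is reminiscent of the variational method in [17]. Lemma A.2 is a version of the information-percolation comparison of [6], [7]. The block averages behind Theorem IV.2 are modeled on Balaban's [18].

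### C. Main Contributions and Organization

Table I shows how the concepts of [1] enter.

| Concept | Form used here |
|---|---|
| path | $\theta_x^t=\exp(th_x)\theta_x$ |
| score in a common tangent space | $S_e=\mathrm{Ad}_{\theta_y}s_e\in\mathfrak g$ |
| nuisance direction | a variable with conditional mean zero given $Y$ |
| efficient score | the conditional mean of the score given $Y$ |
| curvature | $-\sum_a\mathrm{ad}(X_a)^2=\mathrm{id}$ |

*Table I. Efficiency theory for synchronization.*

Our contributions are the following.

- The efficient information about a slowly varying rotation of the boundary of a large square tends to zero (Theorem III.1).
- Correlations decay exponentially under every model with bounded Fisher information (Theorem IV.1). Among compact connected Lie groups, this holds exactly for the semisimple ones (Proposition IV.1).
- Accurate estimation remains possible up to exponentially large distances (Theorem IV.2).

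Section II fixes notation. Sections III and IV state the results, Section V gives applications, and Section VI concludes. The longer proofs are in the Appendix.

## II. Geometric Background and Notation

### A. Concepts Related to Compact Lie Groups

Except in Proposition IV.1, $G$ is a nontrivial compact connected semisimple Lie group. Examples are $SO(N)$ for $N\ge3$ and $SU(N)$ for $N\ge2$. By Weyl's theorem, the universal cover of $G$ is compact.

We give the Lie algebra $\mathfrak g$ the inner product $\langle A,B\rangle=-\mathrm{tr}(\mathrm{ad}A\,\mathrm{ad}B)$, with norm $|\cdot|$. The resulting metric on $G$ is bi-invariant, and its geodesics are translates of one-parameter subgroups.

Let $(X_a)$ be an orthonormal basis of $\mathfrak g$. Since $\mathrm{ad}\,w$ is skew-symmetric, for all $w\in\mathfrak g$ we have
$$\sum_a|[X_a,w]|^2=|w|^2,\qquad -\sum_a[X_a,[X_a,w]]=w. \tag{1}$$
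The second identity follows from the first by polarization. Geometrically, (1) says that the Ricci curvature equals $1/4$.

When $G$ is realized as a closed subgroup of $U(N)$, we write $\|\cdot\|$ for the Frobenius norm.

### B. Notation

Edges of $\mathbb Z^2$ point right or up. For $e=(x,y)$, put $x_e=x$ and $\nabla h(e)=h_y-h_x$. We write $e\subset B$ if both endpoints lie in $B$. The set $B(e,r)$ consists of the vertices within Euclidean distance $r$ of $x_e$.

We use three expectations.

- Under $\mathbb E_\theta$, the configuration $\theta$ is fixed.
- Under $\mathbb E^U_\zeta$, the $\theta_x$ are independent and Haar distributed on the finite set $U$, and $\theta=\zeta$ off $U$.
- Under $\mathbb E$, all the $\theta_x$ are independent and Haar distributed.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $G$ and its matrix realization.

## III. Efficiency Theory for Synchronization on the Planar Grid

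### A. Measurement Models that are Differentiable in Quadratic Mean

We impose differentiability in quadratic mean (DQM) in the intrinsic form of [1].

**Assumption III.1.** Given $\theta$, the $Y_e$ are independent. For $e=(x,y)$, the variable $Y_e$ has density $q_e(\cdot\,;\theta_x^{-1}\theta_y)$ with respect to a $\sigma$-finite measure $\nu_e$ on a standard Borel space. There are $\mathfrak g$-valued scores $s_e(\cdot\,;g)$, with $q_e$ and $s_e$ jointly measurable, such that for every $e$ and $g$,
$$\int\Big\{\sqrt{q_e(\cdot\,;g\exp A)}-\sqrt{q_e(\cdot\,;g)}\,\big(1+\tfrac12\langle s_e(\cdot\,;g),A\rangle\big)\Big\}^2d\nu_e=o(|A|^2)$$
as $A\to0$, and
$$\int\langle s_e(\cdot\,;g),A\rangle^2q_e(\cdot\,;g)\,d\nu_e\le\beta|A|^2\quad\text{for all }A\in\mathfrak g .$$

The model may vary from edge to edge. Since $\beta$ is only an upper bound, we take $\beta\ge2$.

We transport all scores to one frame by setting
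$$S_e=\mathrm{Ad}_{\theta_y}\,s_e(Y_e;\theta_x^{-1}\theta_y).$$
Under $\mathbb E_\theta$, the $S_e$ are independent and centered, with covariance at most $\beta\,\mathrm{id}$.

Along the path $\theta^t_x=\exp(th_x)\theta_x$, the element $g=\theta_x^{-1}\theta_y$ becomes $g\exp\{t\,\mathrm{Ad}_{\theta_y}^{-1}\nabla h(e)+o(t)\}$. DQM implies that finite products of the densities are differentiable in $L^1$. Hence, if $F(Y)$ is bounded and depends only on a finite set $\mathcal E$ of edges,
$$\frac{d}{dt}\mathbb E_{\theta^t}F=\mathbb E_{\theta^t}\Big[F\sum_{e\in\mathcal E}\langle\nabla h(e),S_e\rangle\Big]. \tag{2}$$
This derivative is bounded uniformly in $\theta$ and $t$, so (2) may be integrated over $\theta$.

### B. A Curvature Identity

**Definition III.1.** A $\mathfrak g$-valued function $\Phi(\theta,Y)$ is *covariant on $B$* if the following hold:

- it depends only on $(\theta_x)_{x\in B}$ and $(Y_e)_{e\subset B}$;
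- $\sup_\theta\mathbb E_\theta|\Phi|^2<\infty$;
- $\Phi(k\theta,Y)=\mathrm{Ad}_k\Phi(\theta,Y)$ for all $k\in G$.

We write $\Phi\equiv_U\Phi'$ if $\mathbb E^U_\zeta[\Phi-\Phi'\mid Y]=0$ for every $\zeta$.

Thus $\Phi\equiv_U\Phi'$ means that the difference is a nuisance direction. The relation persists when $U$ is enlarged. It also persists when square-integrable $\Phi$ and $\Phi'$ are bracketed with a square-integrable factor that does not depend on $(\theta_x)_{x\in U}$.

**Lemma III.1.** Let $\Phi$ be covariant on $B$. Let $\eta:\mathbb Z^2\to\mathbb R$ equal $1$ on $B$ and vanish off a finite set $U$. Then
$$\Phi\equiv_U\sum_f\nabla\eta(f)\,[S_f,\Phi].$$

*Proof.* Fix $\zeta$ and a bounded function $F$ of finitely many observations. Put $v=\mathbb E^U_\zeta[F\Phi]$ and $\theta_x^t=\exp(t\eta_xX_a)\theta_x$. Invariance of Haar measure and covariance of $\Phi$ give
$$\mathrm{Ad}_{\exp(-tX_a)}v=\int\mathbb E_{\theta^t}[F(Y)\Phi(\theta,Y)]\,d\theta_U .$$
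The law of $(Y_e)_{e\subset B}$ does not depend on $t$. Condition on these observations and apply (2) to the others. The difference quotients are dominated by a constant times $|\Phi|$, so
$$-[X_a,v]=\mathbb E_\zeta^U\Big[F\,\Phi\sum_f\nabla\eta(f)\langle X_a,S_f\rangle\Big].$$
Apply $[X_a,\cdot\,]$, sum over $a$, and use (1). ∎

**Remark III.1.** The lemma replaces a term linear in the scores by a quadratic one. The variance of the new term is governed by $\sum_f\nabla\eta(f)^2$, which can be arbitrarily small in the plane. On an abelian group the left-hand sides of (1) vanish, and no such replacement is available.

### C. Vanishing of the Efficient Information

**Definition III.2.** An *$(r,\kappa)$-representation of the score* is a family $(\Phi_e)$, indexed by all edges, with these properties:

- (a) $\Phi_e$ is covariant on $B(e,r)$.
- (b) $\Phi_e\equiv_{B(e,r)}S_e$.
- (c) For every $\theta$, we have $\mathbb E_\theta\Phi_e=0$, and $\mathbb E_\theta(\sum_e\langle w_e,\Phi_e\rangle)^2\le\kappa\sum_e|w_e|^2$ for all finitely supported $w$.

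The family $(S_e)$ is a $(1,\beta)$-representation.

**Proposition III.1.** There is an absolute constant $C_0$ with the following property. Let $r,T\ge1$ and $a=T^2/(4\pi T+2C_0)$. If an $(r,\kappa)$-representation exists, then so does a $\big(9e^Tr,\ \kappa^2/(\kappa+a)\big)$-representation.

Let $V=\{0,\dots,L\}^2$, let $U$ be its interior, and put $Y_V=(Y_e)_{e\subset V}$. The law $P_\zeta$ of $Y_V$ under $\mathbb E_\zeta^U$ depends only on the boundary values of $\zeta$. We treat these as the parameter of interest, and the interior values as nuisance. The efficient information in the direction $h:V\to\mathfrak g$ is
$$\mathbb G_\zeta(h)=\mathbb E^U_\zeta\Big(\mathbb E^U_\zeta\Big[\sum_{e\subset V}\langle\nabla h(e),S_e\rangle\,\Big|\,Y_V\Big]\Big)^2 .$$

**Theorem III.1.** There is an absolute constant $C_1$ such that the following holds under Assumption III.1. Let $0<\delta\le1$ and
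$$L\ge\exp\{4\pi\beta+C_1\sqrt\beta\log(\beta/\delta)\}.$$
If $|\nabla h(e)|\le K/L$ for all $e\subset V$, then for every $\zeta$,
$$\mathbb G_\zeta(h)\le16K^2\delta,\qquad \|P_{\exp(h)\zeta}-P_\zeta\|_{L^1}\le4K\sqrt\delta .$$

Both results are proved in Appendix B. Using the original scores alone would give a bound of order $\beta K^2$, however large $L$ is.

## IV. Decay of Posterior Correlations

**Definition IV.1.** For an integer $R\ge1$, let $U_R=\{x:|x|_\infty<R\}$ and
$$\varrho(R)=\sup_{\zeta,\varphi}\ \mathbb E^{U_R}_\zeta\big(\mathbb E^{U_R}_\zeta[\varphi(\theta_0)\mid Y]\big)^2 .$$
Here $\varphi$ ranges over real functions on $G$ with Haar mean $0$ and variance $1$. The *correlation length* $\xi$ is the infimum of all $L>0$ such that $\varrho(R)\le e^{1-R/L}$ for every $R$.

Thus $\varrho(R)$ is the largest fraction of the variance of a function of $\theta_0$ that can be explained by all the data together with the true values outside $U_R$. Conditioning on those values shows that every centered $\varphi\in L^2(G)$ satisfies
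$$\mathbb E\big|\mathbb E[\varphi(\theta_0^{-1}\theta_x)\mid Y]\big|^2\le\varrho(|x|_\infty)\,\|\varphi\|_{L^2}^2,\qquad x\neq0. \tag{3}$$

The next theorem is our main result.

**Theorem IV.1.** Under Assumption III.1,
$$\xi\le\exp\{4\pi\beta+C\sqrt\beta\log\beta\}.$$
In particular, the left side of (3) decays exponentially in $|x|$ for every finite $\beta$.

The following result shows that the length scale must be exponentially large.

**Theorem IV.2.** Let $G\subset U(N)$ and $Y_e=\theta_x^{-1}Z_e\theta_y$, where the $Z_e\in G$ are independent of each other and of $\theta$. Suppose that the law of each $Z_e$ is invariant under conjugation and inversion, and that $\mathbb E\|Z_e-I\|^4\le t^2$ for some $t>0$. Then for every $x$ there is a $G$-valued estimator $\hat g_x(Y)$ with
$$\mathbb E\|\hat g_x-\theta_0^{-1}\theta_x\|^2\le Ct\log(2+|x|).$$

The hypothesis on the group is also necessary.

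**Proposition IV.1.** Let $G$ be a compact connected Lie group that is not semisimple. There are a DQM model with bounded Fisher information and a nontrivial character $\chi:G\to U(1)$ such that
$$\mathbb E\big|\mathbb E[\chi(\theta_0^{-1}\theta_x)\mid Y]\big|^2\ge(2+|x|)^{-C}\quad\text{for all }x.$$

These three results are proved in Appendix C.

**Remark IV.1.** Some regularity of the noise is needed in Theorem IV.1. If each edge is observed exactly with probability close to one and is erased otherwise, the exact edges percolate and correlations do not decay.

## V. Applications

### A. Rotations Observed in Gaussian Noise

Let $G=SO(N)$ with $N\ge3$, and let $Y_e=\theta_x^{-1}\theta_y+\lambda^{-1/2}\Omega_e$. The matrices $\Omega_e$ have independent standard normal entries. Since $|A|^2=(N-2)\|A\|^2$, Assumption III.1 holds with $\beta=\max\{2,\lambda/(N-2)\}$.

**Corollary V.1.** In this model, $\xi<\infty$ for every $\lambda>0$, and $\log\xi\le(4\pi+o(1))\lambda/(N-2)$ as $\lambda\to\infty$. On an $n\times n$ box $\Lambda$, every $G$-valued estimator $\hat\theta$ satisfies
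$$\mathbb E\Big\|\frac1{n^2}\sum_{x\in\Lambda}\theta_x\hat\theta_x^{-1}\Big\|^2\le\frac{C(1+\xi)^2}{n^2}.$$

*Proof.* The bounds on $\xi$ follow from Theorem IV.1. Expand the square and condition on $Y$. By (3), the term indexed by $x\ne y$ is at most $n^{-4}N\varrho(|x-y|_\infty)^{1/2}$. Now sum over $x$ and $y$. ∎

Random guessing gives $N/n^2$. For fixed $\lambda$, no estimator improves on this order in $n$.

### B. Spin Systems on the Nishimori Line

Let $G\subset U(N)$, and let the $Z_e$ be independent with Haar density proportional to $\exp(\lambda\,\mathrm{Re}\,\mathrm{tr}\,Z)$. Let $\xi(\lambda)$ be the correlation length of the model $Y_e=\theta_x^{-1}Z_e\theta_y$.

For a finite set $\Lambda$, let $\langle\cdot\rangle_{\Lambda,Z}$ denote expectation under the disordered Gibbs measure
$$\exp\Big\{\lambda\sum_{e=(x,y)\subset\Lambda}\mathrm{Re}\,\mathrm{tr}(\sigma_xZ_e\sigma_y^{-1})\Big\}\prod_{x\in\Lambda}d\sigma_x,$$
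normalized to have mass one. Models of this type have long-range order at large $\lambda$ in dimension at least three [5].

**Corollary V.2.** Let $\pi$ be a nontrivial irreducible unitary representation of $G$. For every $\lambda>0$ we have $\xi(\lambda)<\infty$, and for all $\Lambda$ and $x,y\in\Lambda$,
$$\mathbb E\big\|\langle\pi(\sigma_x^{-1}\sigma_y)\rangle_{\Lambda,Z}\big\|^2\le(\dim\pi)\,e^{1-|x-y|_\infty/\xi(\lambda)} .$$
Moreover, $e^{c\lambda}\le\xi(\lambda)\le e^{C\lambda}$ for all sufficiently large $\lambda$.

*Proof.* The noise density is a smooth positive class function, so Assumption III.1 holds. Let $\theta'$ be drawn from the posterior given $(Y_e)_{e\subset\Lambda}$. Given $(\theta,Z)$, the field $\sigma_x=\theta'_x\theta_x^{-1}$ has the Gibbs law above. The norm in the statement therefore equals the norm of the posterior mean of $\pi(\theta_x^{-1}\theta_y)$. Apply (3) to its entries.

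The noise density is proportional to $\exp(-\lambda\|Z-I\|^2/2)$. For $\lambda\ge1$, Laplace's method gives $\mathbb E\|Z-I\|^4\le C\lambda^{-2}$. The score has norm at most $C\lambda\|Z-I\|$, so we may take $\beta=C\lambda$. Theorem IV.1 gives the upper bound.

Finally, apply (3) to the centered entries of $\theta_0^{-1}\theta_x$ and compare with Theorem IV.2. This yields $1-\varrho(R)\le C\lambda^{-1}\log(2+R)$. Hence $\varrho(R)\ge1/2$ at $R=\lfloor e^{c\lambda}\rfloor$ for a small $c$, which forces $\xi(\lambda)\ge R/2$. ∎

## VI. Discussions

For semisimple groups, curvature eventually exhausts any finite amount of Fisher information on the planar grid. Corollary V.2 shows that this happens at a length whose logarithm is of the order of the signal-to-noise ratio.

We do not determine the limit of $\lambda^{-1}\log\xi(\lambda)$, and we do not claim that $4\pi$ is optimal. The proof relies on the independence of the scores given $\theta$, which is special to the Bayesian setting. It neither uses nor implies the corresponding statement for ferromagnets without disorder.

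## Appendix

### A. Two Auxiliary Lemmas

Let $\partial$ be the boundary of $[0,1]^2$, with the Euclidean distance.

**Lemma A.1.** If $G$ is simply connected, there is a constant $K_G\ge1$ with the following property. Every $\ell:\partial\to G$ with $\mathrm{Lip}(\ell)\le2\,\mathrm{diam}\,G$ is a pointwise product $\exp(h_1)\cdots\exp(h_m)$, where $h_j:[0,1]^2\to\mathfrak g$ and $\sum_j\mathrm{Lip}(h_j)\le K_G$.

*Proof.* Choose $\epsilon>0$ such that the logarithm is Lipschitz on the closed $\epsilon$-ball about the identity. If two Lipschitz loops $\ell,\ell'$ are uniformly within $\epsilon$, then $\ell=\exp(h)\ell'$ with $h=\log(\ell\ell'^{-1})$. Moreover, $\mathrm{Lip}(h)\le C(\mathrm{Lip}\,\ell+\mathrm{Lip}\,\ell')$. Kirszbraun's theorem extends $h$ to the square with the same constant.

Given one Lipschitz loop, sample a homotopy to the constant identity loop in steps of size at most $\epsilon/3$. Replace the intermediate loops by piecewise geodesic loops within $\epsilon/3$. This gives a finite factorization of that loop.

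By the Arzelà–Ascoli theorem, the loops in the statement have a finite $\epsilon$-net. Factor each member of the net, and use one more factor to reach $\ell$. ∎

**Lemma A.2.** Let $Y_1,\dots,Y_m$ be independent given $\alpha$. Suppose that the law of $Y_j$ depends on $\alpha$ only through $D_j=D_j(\alpha)$, and that any two of its possible laws are within $\Delta\le1$ in $L^1$. Independently for each $j$, let $\tilde Y_j$ equal $D_j$ with probability $\Delta$ and an erasure symbol otherwise. Then every square-integrable $\psi(\alpha)$ satisfies
$$\mathbb E\big(\mathbb E[\psi\mid Y_1,\dots,Y_m]\big)^2\le\mathbb E\big(\mathbb E[\psi\mid\tilde Y_1,\dots,\tilde Y_m]\big)^2 .$$

*Proof.* Replace the observations one at a time. When replacing $Y_j$, work conditionally on all the other current observations. Put
$$u(D_j)=\mathbb E[\psi\mid D_j]-\mathbb E\psi,\qquad v(Y_j)=\mathbb E[u\mid Y_j].$$
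Observing $Y_j$ increases the second moment of the conditional mean by $\mathbb Ev^2$. Observing $\tilde Y_j$ increases it by $\Delta\,\mathbb Eu^2$.

Let $\mathcal K$ be the kernel from $D_j$ to $Y_j$. The Cauchy–Schwarz inequality gives
$$|\mathcal Kv(d)-\mathcal Kv(d')|^2\le\Delta\{\mathcal K(v^2)(d)+\mathcal K(v^2)(d')\}.$$
With $D,D'$ independent copies of $D_j$, it follows that
$$\mathbb Ev^2=\tfrac12\mathbb E\big[(u(D)-u(D'))(\mathcal Kv(D)-\mathcal Kv(D'))\big]\le(\Delta\,\mathbb Eu^2\,\mathbb Ev^2)^{1/2}.$$
Hence $\mathbb Ev^2\le\Delta\,\mathbb Eu^2$. ∎

### B. Technical Details for Section III

#### 1) Proof of Proposition III.1

*The cutoff.* Put $r'=9e^Tr$. Let $\eta_e(x)=\eta(x-x_e)$, where $\eta(0)=1$ and $\eta(z)$ is $1-T^{-1}\log(|z|/7r)$ truncated to $[0,1]$. If $\nabla\eta_e(f)\ne0$, then
$$6r<|x_f-x_e|\le7re^T+1. \tag{4}$$
In that case $B(f,r)$ is disjoint from $B(e,r)$ and contained in $B(e,r')$.

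For an edge starting at $z$ in coordinate direction $i$, the squared increment of $\eta$ is at most $T^{-2}\{z_i^2|z|^{-4}+O(|z|^{-3})\}$. Summing over $i$ and over the annulus (4) gives, with $C_0$ absolute,
$$\sum_f\nabla\eta_e(f)^2\le\frac{2\pi T+C_0}{T^2}=\frac1{2a}. \tag{5}$$

*The new family.* Let $(\Phi_e)$ be an $(r,\kappa)$-representation. With $\omega=a/(\kappa+a)$, define
$$\Phi'_e=(1-\omega)\Phi_e+\omega\sum_f\nabla\eta_e(f)\,[\Phi_f,\Phi_e].$$
By (4), the two entries of each bracket are independent under $\mathbb E_\theta$. So $\Phi'_e$ is centered, square-integrable and covariant on $B(e,r')$.

Lemma III.1 gives $\Phi_e\equiv_{B(e,r')}\sum_f\nabla\eta_e(f)[S_f,\Phi_e]$. Since $\Phi_e$ does not involve $\theta$ on $B(f,r)$, we also have $[S_f,\Phi_e]\equiv_{B(f,r)}[\Phi_f,\Phi_e]$. Therefore $\Phi'_e\equiv_{B(e,r')}\Phi_e\equiv_{B(e,r')}S_e$, which is (b).

*The variance.* Fix $\theta$ and a finitely supported $w$. List the coordinates of the finitely many relevant $\Phi_e$ as scalars $\phi_i$. Their covariance matrix satisfies $0\preceq\Sigma\preceq\kappa I$. Write
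$$H=\sum_e\langle w_e,\Phi_e\rangle,\qquad Q=\sum_{e,f}\nabla\eta_e(f)\langle w_e,[\Phi_f,\Phi_e]\rangle=\sum_{i,j}M_{ij}\phi_i\phi_j ,$$
where $M_{(f,p),(e,q)}=\nabla\eta_e(f)\langle w_e,[X_p,X_q]\rangle$. By (1) and (5),
$$\|M\|^2\le\frac1{2a}\sum_e|w_e|^2 .$$

Call two indices adjacent if the base points of their edges are within $2r$. In any finite list of indices, different connected components are independent.

Suppose that $M_{ij}M_{kl}\ne0$. By (4), $i$ and $j$ lie in different components of the list $(i,j,k,l)$, and so do $k$ and $l$. We claim that
$$\mathbb E_\theta[\phi_i\phi_j\phi_k\phi_l]=\Sigma_{ik}\Sigma_{jl}+\Sigma_{il}\Sigma_{jk}.$$
The left side exists because $\phi_i\phi_j$ and $\phi_k\phi_l$ are square-integrable. If some entry of the list is isolated, both sides vanish. Otherwise the components are $\{i,k\},\{j,l\}$ or $\{i,l\},\{j,k\}$, and independence gives the formula.

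With $\tilde M=\Sigma^{1/2}M\Sigma^{1/2}$, we obtain
$$\mathbb E_\theta Q^2=\|\tilde M\|^2+\mathrm{tr}(\tilde M^2)\le2\kappa^2\|M\|^2\le\frac{\kappa^2}a\sum_e|w_e|^2 .$$
Also $\mathbb E_\theta[HQ]=0$, because in a list $(i,j,k)$ with $M_{ij}\ne0$, either $i$ or $j$ is isolated. Thus (c) holds for $\Phi'$ with constant
$$(1-\omega)^2\kappa+\omega^2\kappa^2/a=\kappa^2/(\kappa+a).\qquad∎$$

#### 2) Proof of Theorem III.1

Iterate Proposition III.1 with $T=\sqrt\beta$, starting from $(r_0,\kappa_0)=(1,\beta)$. Since $\log(1+a/\kappa)\ge a/(\kappa+a)$,
$$(\kappa_j+a\log\kappa_j)-(\kappa_{j+1}+a\log\kappa_{j+1})\ge\frac{a\kappa_j}{\kappa_j+a}+\frac{a^2}{\kappa_j+a}=a .$$
Hence $\kappa_m\le\beta e^{\beta/a-m}$, which is at most $\delta$ for $m=\lceil\beta/a+\log(\beta/\delta)\rceil$.

Here $\beta/a=4\pi\sqrt\beta+2C_0$, and $r=r_m$ satisfies $\log r=m(\sqrt\beta+\log9)$. For a suitable absolute $C_1$, the hypothesis on $L$ therefore implies $L\ge8\beta r/\delta$.

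In the definition of $\mathbb G_\zeta(h)$, replace $S_e$ by the resulting $\Phi_e$ whenever $B(e,r)\subset U$. By (b), the conditional mean is unchanged. At most $4L^2$ edges are replaced, and at most $32rL$ are not. Jensen's inequality, the triangle inequality and (c) give
$$\mathbb G_\zeta(h)^{1/2}\le K\sqrt{4\delta}+K\sqrt{32\beta r/L}\le4K\sqrt\delta .$$

Now integrate (2) over the interior values, whose Haar law is preserved along the path. For $|F(Y_V)|\le1$, we get
$$\Big|\frac d{dt}\int F\,dP_{\exp(th)\zeta}\Big|\le\mathbb G_{\exp(th)\zeta}(h)^{1/2}\le4K\sqrt\delta .$$
Integrating over $t\in[0,1]$ proves the second bound. ∎

### C. Technical Details for Section IV

#### 1) Proof of Theorem IV.1

*Reductions.* We may assume that $G$ is simply connected. Indeed, pull $q_e$ and $\varphi$ back to the universal cover and lift $\zeta$ arbitrarily. This changes neither $\beta$ nor the joint law of $(\varphi(\theta_0),Y)$.

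Set $\delta=(64eK_G)^{-2}$, and let $L$ be the least integer allowed by Theorem III.1. Conditioning on additional values of $\theta$ shows that $\varrho$ is nonincreasing, and clearly $\varrho\le1$. It therefore suffices to prove that $\varrho(nL)\le e^{-n}$ for $n\ge1$.

*Geodesic interpolation.* Divide $[-nL,nL]^2$ into square cells of side $L$, with corners $Li$ for $|i|_\infty\le n$. Call the vertices on cell boundaries the skeleton. Let the $\alpha_i$ be independent Haar elements for $|i|_\infty<n$, and let $\alpha_i$ be the identity for $|i|_\infty=n$.

Fix a Borel choice $\log:G\to\mathfrak g$ of a shortest logarithm. On the side from $Li$ to $Lj$, oriented right or up, define
$$g_{Li+sL(j-i)}=\alpha_i\exp\{s\log(\alpha_i^{-1}\alpha_j)\},\qquad0\le s\le1 .$$
This field is the identity on the outer boundary.

On the skeleton put $\theta_x=g_xW_x$. Here $W_x=\zeta_x$ on the outer boundary, and the other $W_x$ are Haar elements, independent of each other and of $\alpha$. Draw the remaining interior $\theta_x$ independently from Haar measure. Then $\theta$ has exactly the law prescribed by $\mathbb E_\zeta^{U_{nL}}$.

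Revealing $W$ can only increase the quantity to be bounded. So fix $W$ and put $\psi(\alpha)=\varphi(\alpha_0W_0)$.

*Each cell carries little information.* Assign each edge of the box to one cell containing it. Observations outside the box are independent of everything inside and can be discarded. Given $\alpha$, the data of different cells are independent. The data of one cell have a law that is a marginal of $P_{gW}$ for that cell.

Multiplying the four corner variables on the left by $k\in G$ multiplies $g$ on the cell boundary by $k$, and $P_{kgW}=P_{gW}$. So this law depends on $\alpha$ only through the ratios $\alpha_i^{-1}\alpha_j$ of its corners.

After rescaling to $\partial$, the boundary field $g$ has Lipschitz constant at most $2\,\mathrm{diam}\,G$. Factor it by Lemma A.1, and apply Theorem III.1 to each factor in turn. This gives $\|P_{gW}-P_W\|_{L^1}\le4K_G\sqrt\delta$. Lemma A.2 therefore applies with
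$$\Delta=8K_G\sqrt\delta=\frac1{8e}.$$

*Percolation.* In the comparison model, each cell is independently open with probability $\Delta$, and an open cell reveals the ratios of its corners. Consider the set of corners joined to $0$ through open cells.

Suppose that this set misses the outer boundary. Multiplying all its $\alpha_i$ on the left by a common element preserves both the prior and the observations. Then $\alpha_0$ is conditionally Haar distributed, and the conditional mean of $\psi$ is zero.

Otherwise there is a chain of $n$ distinct open cells, starting at the origin, in which consecutive cells share a corner. This event is independent of $\alpha$ and has probability at most $4\cdot8^{n-1}\Delta^n\le e^{-n}$. Since $\mathbb E\psi^2=1$, we conclude that $\varrho(nL)\le e^{-n}$. ∎

#### 2) Proof of Theorem IV.2

Since $G$ is bounded, we may assume that $t\log(2+|x|)$ is below a small constant.

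*Preliminaries.* Let $\mathsf P$ be the orthogonal projection onto $\mathfrak g$ for the real Frobenius inner product. For $k\in G$,
$$\mathsf PI=0,\qquad\mathsf P(k^{-1})=-\mathsf Pk,\qquad\|k-I-\mathsf Pk\|\le C\|k-I\|^2. \tag{6}$$
If the law of $Z$ is invariant under conjugation, then $\mathbb E\,\mathsf PZ$ is central in $\mathfrak g$, and hence zero.

A *mean* of finitely many elements of $G$ is a point of $G$ nearest to their matrix average. Equivalently, it minimizes the average squared distance to them. The set of means commutes with inversion and with left and right translation. If $I$ is a mean, the first-order condition says that $\mathsf P$ annihilates the average.

We fix Borel choices of all minimizers. We make the chosen mean left-equivariant by first translating the first element to $I$.

*One coarse-graining step.* Partition $\mathbb Z^2$ into blocks of $b\times b$ vertices, with $b\ge3$ to be chosen. Until $b$ is fixed, $C$ is independent of $b$, whereas $C_b$ may depend on it. For a block $B$, let
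$$d_B=\min_{\tau\in G^B}\sum_{e=(y,z)\subset B}\|\tau_yY_e\tau_z^{-1}-I\| ,$$
and let $\tau^*$ be a minimizer. If $d_B>1/b$, set $\tau=\tau^*$. Otherwise, choose $\tau$ so that the summands vanish on a fixed spanning tree of $B$.

Let $\theta'_B$ be the mean of $(\theta_y\tau_y^{-1})_{y\in B}$, and put $\varepsilon_y=\theta'_B\tau_y\theta_y^{-1}$. Then $I$ is a mean of $(\varepsilon_y)_{y\in B}$.

Let $E=(B,B')$ be an edge between adjacent blocks. Let $\gamma_y$ be the straight path of length $b$ from $y\in B$ to its translate $y'\in B'$. Write $Y_\gamma$ and $Z_\gamma$ for ordered products along a path.

Define $Y'_E$ as the mean of $(\tau_yY_{\gamma_y}\tau_{y'}^{-1})_{y\in B}$. It is a function of the data. The new noise $Z'_E=\theta'_BY'_E\theta_{B'}'^{-1}$ is a point of $G$ nearest to
$$M=\operatorname{avg}_{y\in B}\ \varepsilon_yZ_{\gamma_y}\varepsilon_{y'}^{-1}.$$

*Two deterministic estimates.* Let $s_B$ and $s_E$ be the sums of $\|Z_e-I\|$ over $e\subset B$ and over $e\subset B\cup B'$, respectively. Taking $\tau=\theta$ shows that $d_B\le s_B$. Hence the norms of the increments of $\tau^*\theta^{-1}$ over the edges of $B$ sum to at most $2s_B$.

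Join each ordered pair of vertices of $B$ by a horizontal segment followed by a vertical one. Each edge is used by at most $b^3$ of the $b^4$ pairs. So the average distance between two values of $\tau^*\theta^{-1}$ is at most $2s_B/b$.

In the tree case, any two values of $\tau\tau^{*-1}$ are within $d_B$ of each other, and $d_B^2\le s_B/b$. Since $G$ is bounded and $I$ is a mean of $\varepsilon$, both cases give
$$\operatorname{avg}_y\|\varepsilon_y-I\|^2\le\operatorname{avg}_{y,z}\|\varepsilon_y-\varepsilon_z\|^2\le\frac{Cs_B}b,\qquad\max_y\|\varepsilon_y-I\|\le6s_B. \tag{7}$$

By (6) and the first-order condition, $\|\operatorname{avg}_y\varepsilon_y^{\pm1}-I\|\le Cs_B/b$. Also $\operatorname{avg}_y\|Z_{\gamma_y}-I\|\le s_E/b$. Expanding $\varepsilon_y\varepsilon_{y'}^{-1}$ about $I$ and using (7), we find
$$\|Z'_E-I\|\le2\|M-I\|\le Cs_E/b. \tag{8}$$

Put $A_e=\mathsf PZ_e$, $A'_E=\mathsf PZ'_E$ and $(\mathcal QA)_E=b^{-2}\sum_{y\in B}\sum_{e\in\gamma_y}A_e$. When $s_E$ is small enough in terms of $b$, both blocks use their trees and the means are unique. Then $A'_E$ is a smooth function of the $A_e$. The first-order contributions of $\varepsilon$ average to zero, so
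$$A'_E=(\mathcal QA)_E+\mathcal B_E(A,A)+O_b(s_E^3), \tag{9}$$
where $\mathcal B_E$ is a deterministic quadratic map with coefficients bounded by $C_b$. By boundedness, (9) also holds when $s_E$ is not small.

The matrix $\mathcal Q$ has entries in $[0,1/b]$, row sums $b$ and column sums $1/b$. By Schur's test, its operator norm on $\ell^2$ is at most $1$.

*Iteration.* Repeat the step to obtain $(\theta^{(j)},Y^{(j)},Z^{(j)})$ for $j\ge0$. The variables on a level-$j$ edge depend only on the original $(\theta,Z)$ inside the union of its two squares of side $b^j$. So families of edges with no common endpoints carry independent noise.

The symmetry $(\theta,Y)\mapsto(k\theta,Y)$ preserves the original law and conjugates every $Z^{(j)}_e$. Hence every $A^{(j)}_e$ is centered.

At a given level, use orthonormal coordinates on $\mathfrak g$ and define:

- $v$, the operator norm of the covariance matrix of all coordinates of the $A_e$;
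- $m$, the supremum of the absolute values of their mixed third moments;
- $f=\sup_e\mathbb E\|Z_e-I\|^4$.

At the next level these satisfy
$$f'\le Cb^{-2}f+C_b(v+f)^2,\qquad m'\le Cb^{-1}m+C_bf,\qquad v'\le v+C_b(m+f). \tag{10}$$

For the first inequality, (6) gives $\mathbb E\|Z_e-I\|\le C\sqrt{v+f}$. Split the edges into four matchings. On each, apply Rosenthal's inequality $\mathbb E(\sum T_i)^4\le C\{(\sum\mathbb ET_i)^4+\sum\mathbb ET_i^4\}$ for independent nonnegative $T_i$. This gives $\mathbb Es_E^4\le C\{b^8(v+f)^2+b^2f\}$. Now use (8).

For the second, (9) shows that replacing $A'$ by $\mathcal QA$ changes a third moment by at most $C_bf$. In a third moment of $\mathcal QA$, only connected triples of edges contribute. There are at most $Cb^2$ of them, each with coefficient at most $b^{-3}$.

For the third, (9) shows that the covariance matrices of $A'$ and $\mathcal QA$ differ entrywise by at most $C_b(m+f)$. Both have a bounded number of nonzero entries in each row, and $\mathcal Q$ has operator norm at most $1$.

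Now fix $b$ so large that the coefficients $Cb^{-2}$ and $Cb^{-1}$ in (10) are at most $1/2$. Initially $v\le t$ and $f\le t^2$, while $m=0$ by inversion symmetry. For small $t$, induction in (10) gives $f_j,m_j\le Ct^2$ and $v_{j+1}\le v_j+Ct^2$, as long as the values of $v$ remain at most $2t$. Consequently,
$$\sup_e\mathbb E\|Z_e^{(j)}-I\|^2\le Ct\qquad\text{for all }j\le c/t. \tag{11}$$

*The estimator.* For a vertex $y$, let $u_j=\lfloor y/b^j\rfloor+(2,0)$, regarded as a vertex of level $j$. Walk right from $u_j$ along level-$j$ edges until reaching a vertex $z$ of the block $u_{j+1}$. This path $\gamma$ has at most $2b$ edges.

The statistic $H_j=Y^{(j)}_\gamma\tau_z^{-1}$ has error
$$\Xi_j=\theta^{(j)}_{u_j}H_j\big(\theta^{(j+1)}_{u_{j+1}}\big)^{-1}=Z^{(j)}_\gamma\varepsilon_z^{-1}.$$
By (7) and (11), $\mathbb E\|\Xi_j-I\|^2\le Ct$. Conjugation invariance and (6) then give $\|\mathbb E\Xi_j-I\|\le Ct$.

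The error $\Xi_j$ involves only original sites whose first coordinate exceeds that of $y$ by an amount in $(b^j,3b^{j+1})$. Hence it is independent of $(\Xi_i)_{i\le j-2}$. For $\Gamma_j=\Xi_0\cdots\Xi_j$, with terms of negative index equal to $I$, it follows that
$$\mathbb E\Gamma_j-\mathbb E\Gamma_{j-1}=\mathbb E\Gamma_{j-2}\,\mathbb E(\Xi_j-I)+\mathbb E[\Gamma_{j-2}(\Xi_{j-1}-I)(\Xi_j-I)]=O(t).$$
Therefore, for $1\le J\le c/t$,
$$\mathbb E\|\Gamma_{J-1}-I\|^2=2\,\mathrm{Re}\,\mathrm{tr}(I-\mathbb E\Gamma_{J-1})\le CJt .$$
Multiply $H_0\cdots H_{J-1}$ on the left by the two observations leading from $y$ to $u_0$. The result estimates $\theta_y^{-1}\theta^{(J)}_{u_J}$ with mean squared error at most $CJt$.

Take the least $J\ge1$ with $b^J\ge|x|_\infty$, and carry out this construction for $y=0$ and $y=x$. The two terminal vertices are joined by at most two level-$J$ edges. Let $\hat g_x$ be the product of the first estimator, the observations along these edges (inverted when traversed backwards), and the inverse of the second estimator. The triangle inequality and (11) bound its mean squared error by $CJt\le Ct\log(2+|x|)$. ∎

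#### 3) Proof of Proposition IV.1

The abelianization of $G$ is a nontrivial torus, so a nontrivial character $\chi$ exists. Let $Y_e=\theta_x^{-1}Z_e\theta_y$ with independent, identically distributed $Z_e$. Take their density to be the square of a smooth nonnegative function that is invariant under conjugation and inversion and supported where $|\arg\chi|<\pi/4$. This model is DQM with bounded Fisher information.

Put $z_e=\arg\chi(Z_e)$. The signed sum $z(\partial p)$ around a unit square $p$ lies in $(-\pi,\pi)$. It therefore equals $\arg\chi(Y_{\partial p})$ and is observed.

Take a path $\gamma$ from $0$ to $x$, and let $\iota$ be the unit electrical current from $0$ to $x$ in a sufficiently large finite box. Then $|\iota_e|\le1$. The standard effective resistance bound for $\mathbb Z^2$ gives $\sum_e\iota_e^2\le C\log(2+|x|)$.

The flow $\gamma-\iota$ is finitely supported and divergence-free, so it equals a finite real combination $\sum_pc_p\,\partial p$. Consider the statistic
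$$\hat\chi=\chi(Y_\gamma)\exp\Big\{-\mathrm i\sum_pc_pz(\partial p)\Big\}=\chi(\theta_0^{-1}\theta_x)\exp\Big\{\mathrm i\sum_e\iota_ez_e\Big\}.$$
The $z_e$ are independent and symmetric, and $\cos u\ge e^{-u^2}$ for $|u|\le1$. Hence
$$\mathbb E\big[\hat\chi\,\overline{\chi(\theta_0^{-1}\theta_x)}\big]=\prod_e\mathbb E\cos(\iota_ez_e)\ge\exp\Big(-\sum_e\iota_e^2\Big)\ge(2+|x|)^{-C}.$$
Since $|\hat\chi|=1$, conditioning on $Y$ and applying the Cauchy–Schwarz inequality completes the proof. ∎
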